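\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cN{\mathcal{N}}
\def\cT{\mathcal{T}}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{Multifractal analysis of critical wave functions of Dirac fermions\\ in a random vector potential}
\author{Claude}
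\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be the massless Dirac operator in the plane, coupled to a Gaussian vector potential with short-range correlations. Its formal zero modes are exponentials of a log-correlated field, and its true low-energy states are predicted to inherit their multifractality. We prove this at every disorder strength. We find the exponents of all positive moments, simultaneously for all eigenfunctions in the critical energy window, and we show that they freeze at strong disorder. We then find the exponents of all positive moments of the local density of states in infinite volume, jointly at two energies. This gives Chalker's scaling law.
\end{abstract}

\section{Introduction}
This paper shows that the low-energy eigenfunctions of a two-dimensional Dirac particle in a random vector potential are multifractal, and identifies their exponents. Such behaviour has been expected since the work of Ludwig, Fisher, Shankar and Grinstein \cite{LFSG} and has been tested numerically \cite{CF}. As far as we know, rigorous results only cover an explicit formal solution at energy zero. Our approach is to study an arbitrary eigenfunction at the thick points of a log-correlated field, as is done for \emph{Gaussian Multiplicative Chaos} (GMC) in \cite{Ber}. The same estimates give the statistics of the \emph{Local Density of States} (LDOS). We begin with some background on the model and on the problem.

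\paragraph{Dirac fermions in a random vector potential}
Let $\omega_1,\omega_2$ be independent white noises on $\R^2\simeq\C$. Let $\rho$ be a smooth, radial probability density supported in the unit disc. For a disorder strength $\gamma>0$, we consider
\begin{equation}\label{eq:H}
H:=\sigma_1(-i\partial_1-A_1)+\sigma_2(-i\partial_2-A_2)\,,\qquad A_j:=\gamma\sqrt{\pi/2}\;\rho*\omega_j\,,
\end{equation}
where $\sigma_1,\sigma_2$ are the Pauli matrices. Since $A$ is smooth, $H$ is essentially self-adjoint on $C_c^\infty(\R^2,\C^2)$ \cite{Chernoff}. This operator was introduced in \cite{LFSG} in connection with the integer quantum Hall transition. It also models surface states of topological superconductors, and it is a standard example of a critical point of Anderson localization \cite{EM}. We set
\begin{equation}\label{eq:alpha0}
\alpha_0:=\begin{cases}2+\gamma^2/2\,,&\text{if }\gamma<2\,,\\ 2\gamma\,,&\text{if }\gamma\geq2\,,\end{cases}
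\qquad z:=\alpha_0-1\,.
\end{equation}
According to \cite{LFSG,HLD,MDH,MRF}, the energy scale associated with a length $L$ is $L^{-z}$. We call $\{|E|\leq L^{-z+o(1)}\}$ the \emph{critical window}.

\paragraph{Multifractality of wave functions}
Let $\psi$ be a normalized eigenfunction in a planar sample of side $L$, and write $\int|\psi|^{2q}\approx L^{-\tau(q)}$. Extended states have $\tau(q)=2(q-1)$ and localized states have $\tau(q)=0$. A prediction going back to Wegner \cite{Wegner} is that $\tau$ is non-linear at a critical point. Two further signatures of criticality are expected: the moments of the LDOS scale anomalously, and intensities at different energies have power-law correlations. The latter property is known as Chalker scaling \cite{CD}. See \cite{EM} for a review.

For the operator \eqref{eq:H}, the equation $H\psi=0$ has formal solutions with $|\psi|^2=e^{\pm\gamma X}$, where $X$ is a mollified Gaussian free field. Their exponents, and a freezing transition at $\gamma=2$, were found in \cite{LFSG,CMW,CCFGM}. Such exponentials are now well understood mathematically, see \cite{RV,Ber} for $\gamma<2$ and \cite{MRV,BH} for $\gamma>2$. However, they are not square integrable in the plane, and on a torus $H$ has almost surely no kernel. No formula is available for the true eigenfunctions. Their multifractality and Chalker scaling were observed numerically, also in the frozen phase, by Chou and Foster \cite{CF}.

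Rigorous results on fractal eigenfunctions include those for point scatterers in momentum space \cite{KU,KU2} and for the mean-field Rosenzweig--Porter model \cite{vSW}. For Gaussian magnetic fields, Wegner estimates and localization results can be found in \cite{Ueki}. We do not know of an earlier computation of a non-linear $\tau$, beyond explicit zero modes, for an ergodic operator with short-range disorder in finite dimension.

\subsection{Main results}
Precise statements are given in Sections~\ref{sec:eig} and~\ref{sec:ldos}. All the exponents are expressed through
\begin{equation}\label{eq:xi}
\xi(q):=\alpha_0q-\tfrac12\gamma^2q^2\,,\qquad q_c:=2/\gamma\,,\qquad q_*:=\alpha_0/\gamma^2\geq q_c\,.
\end{equation}

\paragraph{Multifractal analysis of eigenfunctions}
Consider $H$ on a torus of side $L$. In Theorem~\ref{th:eig} and Corollary~\ref{cor:torus} we prove that, for $\gamma>0$ and $q>0$, with probability tending to one, \emph{every} normalized eigenfunction in the critical window satisfies
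\begin{equation}\label{eq:tau}
\int|\psi|^{2q}=L^{-\tau(q)+o(1)}\,,\qquad
\tau(q):=\begin{cases}\xi(q)-2\,,&\text{if }q\leq q_c\,,\\ (\alpha_0-2\gamma)q\,,&\text{if }q\geq q_c\,.\end{cases}
\end{equation}
Moreover, for $\alpha\in(\alpha_0-2\gamma,\alpha_0]$, the set $\{|\psi|^2\geq L^{-\alpha}\}$ has area $L^{f(\alpha)+o(1)}$, where
\begin{equation}\label{eq:f}
f(\alpha):=2-\frac{(\alpha_0-\alpha)^2}{2\gamma^2}\,.
\end{equation}
For $\gamma\geq2$ we have $\tau(q)=0$ for all $q\geq q_c$, which is the predicted freezing. The theorem is local and does not depend on boundary conditions.

\paragraph{Multifractal analysis of the LDOS}
Let $\nu(E)$ be the LDOS at the origin of the operator on the whole plane, integrated over $[-E,E]$. In Theorem~\ref{th:ldos} we prove that, for $\gamma>0$ and $q>0$,
\begin{equation}\label{eq:zeta}
\E[\nu(E)^q]=E^{\zeta(q)/z+o(1)}\quad\text{as }E\searrow0\,,\qquad \zeta(q):=\xi(q\wedge q_*)\,.
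\end{equation}
The saturation at $q_*$ is the one predicted for normalized log-correlated weights in \cite{Fyo}. We also find the typical value of $\nu(E)$, its log-normal upper tail, and its joint moments at two energies. Chalker scaling is the content of Corollary~\ref{cor:chalker}.

\medskip
The idea of the proof is as follows. Each component of an eigenfunction is a formal zero mode times an unknown amplitude $u$. The moments of $e^{\gamma X}$ come from the thick points of $X$, which occupy a vanishing fraction of the sample. The difficulty is that $u$ depends on $X$, so it could be very large or very small precisely at these points. In \cite[Proposition~3.4]{Ber}, building on \cite{Barral,RV}, Bertacco finds the mass of a GMC measure near thick points by sampling them from an auxiliary chaos and applying Girsanov's theorem. We apply this idea to the \emph{opposite} chaos $e^{-\gamma X}$, which controls the regularity of $u$ through the Cauchy integral formula. The shift that makes a point thick can only decrease the opposite chaos. Hence $u$ is at least as regular at thick points as at typical points, and it takes nearly the same values on both sets. The second ingredient is a bound on holomorphic functions in terms of their $L^2$ norm against a chaos measure. It removes the need for boundary conditions and, by duality, produces compactly supported states of low energy.

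\subsection{Structure of the paper}
Section~\ref{sec:prelim} introduces the log-correlated field and collects moment estimates. Section~\ref{sec:eig} deals with eigenfunctions and Section~\ref{sec:ldos} with the LDOS. The two analytic propositions on which they rest are proved in Appendix~\ref{app:props}. Appendix~\ref{app:neg} treats negative moments at strong disorder, and Appendix~\ref{app:gauss} lists the Gaussian inequalities that we use.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Basic notation}
We write $B(x,r)$ for the closed disc, $B_r:=B(0,r)$, and $|U|$ for the area of $U$. Constants, including those implicit in $\lesssim$, may depend on $\gamma$, $\rho$ and on fixed exponents.

Our random variables depend on a large parameter $L$, and bounds are uniform in any further point or scale on which they depend. ``With high probability'' means with probability tending to one as $L\to\infty$. We call $\Xi\geq0$ \emph{subpolynomial} if $\E[\Xi^m]\leq L^{o(1)}$ for all $m>0$, and \emph{tame} if this holds for all $m\in(0,q_*)$. We write $a\prec b$ if $a\leq\Xi b$, where $\Xi$ is subpolynomial and does not depend on the function being estimated. The following facts are consequences of the inequalities of H\"older and Markov.
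\begin{itemize}
\item Finite products of subpolynomial variables, and maxima of $L^{O(1)}$ of them, are subpolynomial.
\item A tame variable times a subpolynomial one is tame, and so is a sum of $O(\log L)$ tame variables.
\item For each $\eta>0$, a tame variable is at most $L^\eta$ with high probability.
\end{itemize}
If $G$ is a centred Gaussian linear functional of the noise, then $\P^G$ denotes the measure with density $e^{G-\Var(G)/2}$. If $\Var(G)=O(\log L)$, subpolynomial variables remain so under $\P^G$, since $\E^G[\Xi^m]\leq(L^{O(1)}\E[\Xi^{2mk}])^{1/(2k)}$ for all $k\geq1$.

\subsection{The underlying log-correlated field}
Consider the distribution $\Theta_0:=\frac{i\gamma}{\sqrt{8\pi}}\,\frac1x*(\omega_1+i\omega_2)$, which is defined modulo constants, and let $\Theta:=\rho*\Theta_0$. Then $\Theta$ is smooth and
\begin{equation}\label{eq:Theta}
2i\bar\partial\Theta=-(A_1+iA_2)\,.
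\end{equation}
The field $h:=2\gamma^{-1}\operatorname{Re}\Theta_0$ satisfies $\Delta h=-\sqrt{2\pi}(\partial_1\omega_2-\partial_2\omega_1)$ and has spectral density $2\pi|p|^{-2}$. It is therefore the whole-plane Gaussian free field, with covariance $-\log|x-y|$ on test functions of zero mean. For $\ell\geq1$, let $X_\ell:=\rho_\ell*h$, where $\rho_\ell:=\ell^{-2}\rho(\cdot/\ell)$, and let $X:=X_1$. Differences $X_\ell(x)-X_{\ell'}(y)$ are well defined. Their covariances are obtained by bilinearity from the standard estimate
\begin{equation}\label{eq:cov}
-\iint\rho_\ell(x-x')\rho_{\ell'}(y-y')\log|x'-y'|\,\d x'\d y'=-\log(\ell+\ell'+|x-y|)+O(1)\,.
\end{equation}
In particular, if $W_\ell:=X(0)-X_\ell(0)$, then for $\ell,\ell'\geq1$ and $|y|\leq4\ell$,
\begin{equation}\label{eq:shift}
\Cov\big(X(y)-X_\ell(0),W_{\ell'}\big)=\log_+\frac{\ell\wedge\ell'}{1+|y|}+O(1)\,.
\end{equation}
Taking $y=0$ gives $\Cov(W_\ell,W_{\ell'})=\log(\ell\wedge\ell')+O(1)$.

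\begin{lemma}\label{lm:osc}
The variables $1+\sup_{B_{200L}}|A|$ and $\exp(\sup_{B_{200L}}|\nabla X|)$ are subpolynomial.
\end{lemma}
\begin{proof}
The fields $A$ and $\nabla X$ are smooth, stationary and Gaussian. By Lemma~\ref{lm:conc}, their suprema over a unit disc have Gaussian tails. We then take a maximum over $O(L^2)$ discs.
\end{proof}

\subsection{Properties of the chaos measures}
By the scale invariance of $h$, the usual moment bounds for subcritical GMC take the following form.

\begin{proposition}[{\cite[Proposition~2.3]{Ber}, \cite[Theorems~2.11 and~2.12]{RV}}]\label{pr:gmc}
Let $a\in[0,2)$, let $q\in\R$ satisfy $qa^2<4$, and let $U$ be a disc or a square centred at the origin. Then
\[
\sup_{\ell\geq1}\E\Big[\Big(\ell^{-2-a^2/2}\int_{\ell U}e^{a(X(y)-X_\ell(0))}\d y\Big)^q\Big]<\infty\,.
\]
\end{proposition}

At scale $L$ we use the field and the measures
\[
Y:=X-X_L(0)\,,\qquad m^\pm:=L^{-\alpha_0}e^{\pm\gamma Y}\,,\qquad \mu^\pm(\d x):=m^\pm(x)\,\d x\,.
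\]
For $\ell\geq1$, the mass of a disc factorizes as
\begin{equation}\label{eq:factor}
\mu^\pm(B(x,\ell))=\Big(\frac\ell L\Big)^{\alpha_0}e^{\pm\gamma(X_\ell(x)-X_L(0))}Z^\pm(x,\ell)\,,\qquad
Z^\pm(x,\ell):=\ell^{-\alpha_0}\int_{B(x,\ell)}e^{\pm\gamma(X(y)-X_\ell(x))}\d y\,.
\end{equation}

\begin{lemma}\label{lm:Z}
Let $\gamma>0$ and $1\leq\ell\leq100L$. Then $1/Z^\pm(x,\ell)$ is subpolynomial, while $Z^\pm(x,\ell)$ and $Z^+(x,\ell)Z^-(x,\ell)$ are tame.
\end{lemma}
\begin{proof}
We may take $x=0$. If $\gamma<2$, then $q_*<4/\gamma^2$, and the claims on $Z^\pm$ and $1/Z^\pm$ follow from Proposition~\ref{pr:gmc}. If $\gamma\geq2$, then $q_*=2/\gamma\leq1$. By Lemma~\ref{lm:osc},
\[
Z^\pm\prec\ell^{-2\gamma}\sum_{y\in\Z^2\cap B_{\ell+1}}e^{\pm\gamma(X(y)-X_\ell(0))}\,.
\]
By subadditivity, the moment of order $2/\gamma$ of the right-hand side is $\lesssim\ell^{-4}\ell^2\ell^2=1$. Hence $Z^\pm$ is tame. Its negative moments are treated in Appendix~\ref{app:neg}.

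For the product, add to $X-X_\ell(0)$ an independent Gaussian constant $\Omega$ of bounded variance, so that all covariances on $B_\ell$ are non-negative. Then $e^{\gamma\Omega}Z^+$ is an increasing function of this field and $e^{-\gamma\Omega}Z^-$ is a decreasing one. Lemma~\ref{lm:pitt}, applied to Riemann sums, gives $\E[(Z^+Z^-)^q]\lesssim\E[(Z^+)^q]\,\E[(Z^-)^q]$ for $q>0$.
\end{proof}

The regularity of eigenfunctions will be measured by the following potentials of $\mu^-$:
\begin{equation}\label{eq:V}
V_R(x):=\int_{B_{4L}}\frac{L^2R^2}{(1+|x-y|)^2(R+|x-y|)^2}\,\mu^-(\d y)\,,\qquad 1\leq R\leq L\,,\quad x\in B_{3L}\,.
\end{equation}

\begin{lemma}\label{lm:V}
Let $\kappa:=1\wedge\frac{z-1}2>0$.
\begin{enumerate}[label=(\roman*)]
\item The variable $(L/R)^\kappa\int_{B_{3L}}V_R\,\d\mu^+$ is tame.
\item There is $p>0$ such that $\E[V_R(x)^p]\leq L^{o(1)}(R/L)^{\kappa p}$.
\item If $Q\subset B_{3L}$ is a square of side $R$, then $|Q|^{-1}\int_QV_R\,\d x\lesssim(\log L)\inf_QV_R$.
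\end{enumerate}
\end{lemma}
\begin{proof}
Let $\ell$ range over the powers of two in $[1,16L]$. Then
\begin{equation}\label{eq:dyadic}
V_R(x)\lesssim\sum_\ell\Big(1\wedge\frac R\ell\Big)^2v_\ell(x)\,,\qquad
v_\ell(x):=\frac{L^2}{\ell^2}\,\mu^-(B(x,\ell))=\Big(\frac\ell L\Big)^{z-1}e^{-\gamma(X_\ell(x)-X_L(0))}Z^-(x,\ell)\,.
\end{equation}
Since $(1\wedge R/\ell)^2\ell^\kappa\leq R^\kappa$, it is enough to prove (i) and (ii) with $(V_R,R)$ replaced by $(v_\ell,\ell)$.

For (i), cover $B_{3L}$ by $O(L^2/\ell^2)$ discs $B(c,\ell)$. The coarse fields in \eqref{eq:factor} cancel in the product of the two masses, so that
\[
\int_{B(c,\ell)}v_\ell\,\d\mu^+\leq\frac{L^2}{\ell^2}\,\mu^-(B(c,2\ell))\,\mu^+(B(c,2\ell))\lesssim\Big(\frac\ell L\Big)^{2z}Z^+(c,2\ell)Z^-(c,2\ell)\,.
\]
Let $0<q<q_*$. By Lemma~\ref{lm:Z}, and by Minkowski's inequality or subadditivity,
\[
\E\Big[\Big(\int_{B_{3L}}v_\ell\,\d\mu^+\Big)^q\Big]^{1/q}\leq L^{o(1)}(\ell/L)^{2z-2/(q\wedge1)}\,.
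\]
As $q\nearrow q_*$, the exponent tends to $2z-2$ if $\gamma<2$, and to $3\gamma-2$ otherwise. Both limits exceed $\kappa$.

For (ii), take $p\in(0,1]$ with $2p<q_*$ and $\gamma^2p\leq(z-1)/2$. The Cauchy--Schwarz inequality gives $\E[v_\ell(x)^p]\leq L^{o(1)}(\ell/L)^{(z-1)p-\gamma^2p^2}$, as required.

For (iii), let $x'\in Q$. The quantities $R+|x-y|$ and $R+|x'-y|$ are comparable for $x\in Q$. Moreover, the mean of $(1+|x-y|)^{-2}$ over $x\in Q$ is $\lesssim\log(2R)(R+|x'-y|)^{-2}$. We conclude by Fubini's theorem.
\end{proof}

\subsection{The Dirac operator}
We have $H(\psi_1,\psi_2)=(D^\dagger\psi_2,D\psi_1)$, where $D^\dagger$ is the formal adjoint of
\begin{equation}\label{eq:D}
D:=-2i\bar\partial-(A_1+iA_2)=-2i\,e^{\Theta}\,\bar\partial\,e^{-\Theta}\,.
\end{equation}
The second equality follows from \eqref{eq:Theta}.

\begin{remark}\label{rm:sym}
The complex conjugate of $D^\dagger\psi_2$ is $-D'\bar\psi_2$, where $D'$ is the operator $D$ with $-A$ in place of $A$. Every estimate on $\psi_1$ therefore holds for $\bar\psi_2$ with $-X$ in place of $X$. These two fields have the same law.
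\end{remark}

\begin{lemma}\label{lm:ell}
Let $x\in B_{5L}$, and suppose that $\psi$, $H\psi$ and $H^2\psi$ belong to $L^2(B(x,3))$. Then $\psi$ is continuous on $B(x,2)$, and $\sup_{B(x,2)}|\psi|\prec\sum_{k=0}^2\|H^k\psi\|_{L^2(B(x,3))}$.
\end{lemma}
\begin{proof}
Interior estimates for $\partial$ and $\bar\partial$ show that $\psi$ and $H\psi$ are locally in $W^{1,2}\subset L^4$. Applied again, they show that $\psi$ is locally in $W^{1,4}\subset C^0$. The constant is $\lesssim(1+\sup_{B(x,3)}|A|)^2$, so Lemma~\ref{lm:osc} applies.
\end{proof}

\section{Multifractal analysis of eigenfunctions}\label{sec:eig}
Let $\Lambda:=[-L/2,L/2]^2$ and $\delta\in(0,1)$. We denote by $\cE_{L,\delta}$ the set of all $\psi$ with $\|\psi\|_{L^2(B_{6L})}\leq1$ that solve $H\psi=E\psi$ in the interior of $B_{6L}$ for some $|E|\leq L^{-z+\delta}$. No boundary condition is imposed. Recall $\tau$ and $f$ from \eqref{eq:tau} and \eqref{eq:f}.

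\begin{theorem}\label{th:eig}
Let $\gamma>0$, $q>0$, $\alpha\in(\alpha_0-2\gamma,\alpha_0]$ and $\eta>0$. There exists $\delta>0$ such that the following holds with high probability. Every $\psi\in\cE_{L,\delta}$ satisfies
\begin{equation}\label{eq:upper}
\int_\Lambda|\psi|^{2q}\leq L^{-\tau(q)+\eta}\,,\qquad\big|\{x\in\Lambda:|\psi(x)|^2\geq L^{-\alpha}\}\big|\leq L^{f(\alpha)+\eta}\,.
\end{equation}
If in addition $\|\psi\|_{L^2(\Lambda)}\geq L^{-\delta}$, then
\begin{equation}\label{eq:lower}
\int_\Lambda|\psi|^{2q}\geq L^{-\tau(q)-\eta}\,,\qquad\big|\{x\in\Lambda:|\psi(x)|^2\geq L^{-\alpha}\}\big|\geq L^{f(\alpha)-\eta}\,.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:torus}
Let $H_L$ be the operator \eqref{eq:H} on the torus $\R^2/L\Z^2$, built from white noises on this torus. For $\gamma,q,\alpha,\eta$ as above, there exists $\delta>0$ such that the following holds with high probability. The operator $H_L$ has at least $L^{\delta/(2z)}$ eigenvalues in $[-L^{-z+\delta},L^{-z+\delta}]$. Every normalized eigenfunction with eigenvalue in this interval satisfies \eqref{eq:upper} and \eqref{eq:lower}, with the torus in place of $\Lambda$.
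\end{corollary}

\begin{remark}
As in \eqref{eq:D}, the blocks of $H_L$ are conjugate to operators with constant coefficients, given by the mean of $A$. This mean has a density, so $H_L$ has almost surely no kernel. Thus the corollary is about eigenfunctions of non-zero energy. In particular, it covers the $n$ eigenvalues closest to zero, for every fixed $n$.
\end{remark}

\begin{remark}
We do not treat negative $q$, nor corrections of size $L^{o(1)}$. For $|E|\gg L^{-z}$ the theorem describes an eigenfunction only up to the length $|E|^{-1/z}$. Beyond that length, different exponents are expected \cite{CF}.
\end{remark}

The proof rests on two propositions. Fix the additive constant in $\Theta$ so that $2\operatorname{Re}\Theta=\gamma Y$. For a scalar function $\phi\in W^{1,2}(B_{4L})$, we define its \emph{amplitude} $u$ and a norm by
\begin{equation}\label{eq:amp}
u:=L^{\alpha_0/2}e^{-\Theta}\phi\,,\qquad \cN_L(\phi):=\|\phi\|_{L^2(B_{4L})}+L^z\|D\phi\|_{L^2(B_{4L})}\,.
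\end{equation}
Thus $|\phi|^2=m^+|u|^2$. We also let
\begin{equation}\label{eq:S}
S:=1+\int_{B_{3L}\setminus B_L}V_L\,\d\mu^+\,,\qquad U_R:=V_R+(R/L)^2S\,,\qquad \Gamma_L^+:=m^+(0)\big(S+V_L(0)\big)\,.
\end{equation}
The variable $S$ is tame by Lemma~\ref{lm:V}. We define $\Gamma_L^-$ as $\Gamma_L^+$ with $-X$ in place of $X$, and $\Gamma_L:=\Gamma_L^++\Gamma_L^-$.

\begin{proposition}\label{pr:reg}
The following bounds hold for all $\phi\in W^{1,2}(B_{4L})$.
\begin{enumerate}[label=(\roman*)]
\item We have $\sup_{B_1}|\phi|^2\prec\big(\cN_L(\phi)+L^z\|D\phi\|_{L^\infty(B_2)}\big)^2\,\Gamma_L^+$.
\item For each square $Q\subset\Lambda$ of side $R\geq1$, there is $u_Q\in\C$ such that
\[
|u(x)-u_Q|^2\prec\big(\cN_L(\phi)+L^z\|D\phi\|_{L^\infty(B_{2L})}\big)^2\,U_R(x)\,,\qquad x\in Q\,.
\]
\end{enumerate}
The subpolynomial factors do not depend on $\phi$, $Q$ or $x$.
\end{proposition}

\begin{proposition}\label{pr:test}
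There is $\phi_L\in W^{1,2}(\R^2)$, supported in $B_{3L}$ and with $D\phi_L=0$ on $B_{2L}$, such that
\[
|\phi_L(0)|^2=L^{-\alpha_0}e^{\gamma W_L}\,,\qquad\|D\phi_L\|_2\prec L^{-z}\,,\qquad\|\phi_L\|_2^2\prec S+\mu^+(B_L)\big(1+\mu^-(B_{3L})\big)\,.
\]
Moreover, for each $\eta>0$, we have $\|\phi_L\|_2\geq L^{-\eta}$ with high probability.
\end{proposition}

Both are proved in Appendix~\ref{app:props}. The upper bounds come from the next lemma, which we state for two scales in view of Section~\ref{sec:ldos}.

\begin{lemma}\label{lm:Gamma}
Let $q,q'\geq0$ with $q+q'<q_*$, and let $L'=L^\theta$ with $\theta\in(0,1]$. For every subpolynomial $\Xi$,
\[
\E\big[\Xi\,\Gamma_L^q\,\Gamma_{L'}^{q'}\big]\leq L^{o(1)}(L/L')^{-\xi(q)}(L')^{-\xi(q+q')}\,.
\]
\end{lemma}
\begin{proof}
By H\"older's inequality and the continuity of $\xi$, we may take $\Xi=1$. By \eqref{eq:dyadic},
\[
m^+(0)v_\ell(0)=L^{-\alpha_0}(\ell/L)^{z-1}e^{\gamma W_\ell}Z^-(0,\ell)\,.
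\]
Since $z>1$, it follows that $L^{\alpha_0}\Gamma_L^+$ is bounded by a constant times a sum of $O(\log L)$ terms $e^{\gamma W_\ell}T$. In each term, either $\ell\leq16L$ and $T=Z^-(0,\ell)$, or $\ell=L$ and $T=S$. In both cases $T$ is a tame functional of $X-X_\ell(0)$ with the following property:
\begin{quote}
$(*)$ If we add to the field a function that is at least $-s$ on $B_{4\ell}$, with $s\geq0$, and is $O(1)$ on $B_{4\ell}\setminus B_\ell$, then $T$ is multiplied by at most $O(e^{\gamma s})$.
\end{quote}
The same holds for $\Gamma_L^-$ with the signs reversed, and at scale $L'$. By symmetry, it remains to bound
\[
I_\pm:=\E\big[e^{G}\,T^q(T')^{q'}\big]=e^{\Var(G)/2}\,\E^G\big[T^q(T')^{q'}\big]\,,\qquad G:=\gamma(qW_\ell\pm q'W_{\ell'})\,,
\]
where $e^{\pm\gamma W_{\ell'}}T'$ is a term of $\Gamma_{L'}^\pm$. Let $k:=\ell\wedge\ell'$. Then
\[
e^{\Var(G)/2}\lesssim\ell^{\gamma^2q^2/2}\,(\ell')^{\gamma^2q'^2/2}\,k^{\pm\gamma^2qq'}\,.
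\]
By Lemma~\ref{lm:girsanov}, the shifts of the fields under $\P^G$ are given by \eqref{eq:shift}.

For $I_+$, property $(*)$ applies to $T$ and $T'$ with $s=O(1)$. For $I_-$, it applies to $T$ with $s=\gamma q'\log k+O(1)$, and its reversed form applies to $T'$ with $s=\gamma q\log k+O(1)$. This costs a factor $k^{2\gamma^2qq'}$, which turns $k^{-\gamma^2qq'}$ into $k^{\gamma^2qq'}$. Finally, $\E[T^q(T')^{q'}]\leq L^{o(1)}$ by H\"older's inequality, because $q+q'<q_*$. In both cases,
\[
I_\pm\leq L^{o(1)}L^{\gamma^2q^2/2}(L')^{\gamma^2(q'^2+2qq')/2}\,.
\]
Multiplying by $L^{-\alpha_0q}(L')^{-\alpha_0q'}$ gives the claim.
\end{proof}

We turn to the lower bounds. Let $\cE^1_{L,\delta}$ be the set of $\psi\in\cE_{L,\delta}$ with $\int_\Lambda|\psi_1|^2\geq L^{-2\delta}/2$, and let $u$ be the amplitude of $\psi_1$. By Lemma~\ref{lm:ell} and Proposition~\ref{pr:reg}(ii), with high probability,
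\begin{equation}\label{eq:osc}
|u(x)-u_Q|^2\leq L^{3\delta}U_R(x)
\end{equation}
for all such $\psi$, all squares $Q\subset\Lambda$ of side $R\geq1$, and all $x\in Q$. We first show that $u$ is not small on a set of almost full dimension.

\begin{lemma}\label{lm:typical}
Let $\delta<\kappa/13$. With high probability, every $\psi\in\cE^1_{L,\delta}$ satisfies
\[
\big|\{x\in\Lambda:|u(x)|\geq L^{-2\delta}\}\big|\geq L^{2-13\delta/\kappa}\,.
\]
\end{lemma}
\begin{proof}
Partition $\Lambda$ into squares $Q$ of side $R$, where $L/R=\lceil L^{6\delta/\kappa}\rceil$. Let $\bar U_Q$ be the Lebesgue mean of $U_R$ over $Q$. By Lemma~\ref{lm:V}(i) and (iii), and since $S$ and $\mu^+(\Lambda)$ are tame, with high probability
\[
\int_\Lambda U_R\,\d\mu^++\sum_Q\bar U_Q\,\mu^+(Q)\leq L^{-11\delta/2}\,,\qquad\mu^+(\Lambda)\leq L^\delta\,.
\]
Since $\int_\Lambda|u|^2\d\mu^+\geq L^{-2\delta}/2$, the estimate \eqref{eq:osc} gives, for large $L$,
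\[
\sum_Q|u_Q|^2\mu^+(Q)\geq\tfrac15L^{-2\delta}>\sum_Q\big(8L^{3\delta}\bar U_Q+4L^{-4\delta}\big)\mu^+(Q)\,.
\]
Hence some square satisfies $|u_Q|^2\geq8L^{3\delta}\bar U_Q+4L^{-4\delta}$. On at least half of this square we have $U_R\leq2\bar U_Q$. There, \eqref{eq:osc} yields $|u|\geq|u_Q|/2\geq L^{-2\delta}$.
\end{proof}

The next lemma transfers this information to the thick points of $X$.

\begin{lemma}\label{lm:thick}
Let $a\in[0,2)$ and $t\in(0,1/2)$. If $\delta$ is small enough, then with high probability every $\psi\in\cE^1_{L,\delta}$ satisfies
\[
\big|\{x\in\Lambda:|\psi_1(x)|^2\geq L^{-\alpha_0+\gamma(a-5t)}\}\big|\geq L^{2-a^2/2-3t}\,.
\]
\end{lemma}
\begin{proof}
Partition $\Lambda$ into squares $Q$ with centres $c_Q$ and side $R$, where now $L/R=\lceil L^t\rceil$. We introduce an auxiliary chaos that only sees the scales below $R$:
\[
\pi_a(\d x):=L^{-2}R^{-a^2/2}e^{aG_x}\,\d x\,,\qquad G_x:=X(x)-X_R(c_Q)\,,\quad x\in Q\,.
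\]
Note that $\pi_0$ is the normalized Lebesgue measure. By Proposition~\ref{pr:gmc},
\begin{equation}\label{eq:spread}
\max_Q\ \pi_0(Q)/\pi_a(Q)\prec1\,.
\end{equation}
Let $\cB_a$ be the set of $x\in\Lambda$ for which, with $Q\ni x$, at least one of the following holds:
\[
V_R(x)>L^{-\kappa t/2}\,,\qquad|G_x-a\log R|>t\log L\,,\qquad|X_R(c_Q)-X_L(0)|>t\log L\,.
\]
This set does not depend on $\psi$. Since $\Var(G_x)=\log R+O(1)$,
\[
\E[\pi_a(\cB_a)]\lesssim\sup_{x\in\Lambda}\P^{aG_x}(x\in\cB_a)\,.
\]
By Lemma~\ref{lm:girsanov} and \eqref{eq:cov}, under $\P^{aG_x}$ the field $Y(y)$ is shifted by $a\log\frac{R+|x-y|}{1+|x-y|}+O(1)$, which is bounded below. As $V_R$ is an integral of $e^{-\gamma Y}$, the shift increases it by at most a constant factor. By Lemma~\ref{lm:V}(ii), the first condition thus has probability at most $L^{-\kappa tp/2+o(1)}$. The other two conditions involve Gaussian variables with mean $O(1)$ and variance at most $\log L+O(1)$, so they have probability at most $L^{-t^2/2+o(1)}$. The same reasoning applies with $0$ in place of $a$. Therefore, for some $c>0$ independent of $\delta$, with high probability
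\begin{equation}\label{eq:bad}
\pi_a(\cB_a)+\pi_0(\cB_0)\leq L^{-c}\,,\qquad S\leq L^t\,.
\end{equation}

From now on, $\delta$ is small in terms of $t$ and $c$. If $x\in Q$ lies outside $\cB_0$, or outside $\cB_a$, then $U_R(x)\leq2L^{-\kappa t/2}$, and \eqref{eq:osc} gives
\begin{equation}\label{eq:close}
|u(x)-u_Q|\leq L^{-2\delta}/3\,.
\end{equation}
Let $F$ be the union of the squares that contain a point outside $\cB_0$ at which $|u|\geq L^{-2\delta}$, and let $\cT:=F\setminus\cB_a$. By \eqref{eq:close}, we have $|u|\geq L^{-2\delta}/3$ on $\cT$. Since $Y\geq(a-4t)\log L-O(1)$ on $\cT$, it follows that $|\psi_1|^2\geq L^{-\alpha_0+\gamma(a-5t)}$ there.

It remains to bound $|\cT|$. Lemma~\ref{lm:typical} and \eqref{eq:bad} give $\pi_0(F)\geq L^{-13\delta/\kappa}/2$. By \eqref{eq:spread} and \eqref{eq:bad}, with high probability and for all $\psi$,
\[
\pi_a(\cT)\geq L^{-14\delta/\kappa}-L^{-c}\geq L^{-t}\,.
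\]
The density of $\pi_a$ on $\cT$ is at most $L^{-2+a^2/2+2t}$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:eig}]
\emph{Upper bounds.} Let $\Gamma_L(x)$ be the translate of $\Gamma_L$ centred at $x\in\Z^2\cap B_L$. By Proposition~\ref{pr:reg}(i), Remark~\ref{rm:sym} and Lemma~\ref{lm:ell}, we have $\sup_{B(x,1)}|\psi|^2\prec L^{2\delta}\Gamma_L(x)$ for all $\psi\in\cE_{L,\delta}$. If $q<q_c$, then Lemma~\ref{lm:Gamma} and Markov's inequality show that, with high probability,
\begin{equation}\label{eq:sum}
\sup_{\psi\in\cE_{L,\delta}}\ \sum_{x\in\Z^2\cap B_L}\ \sup_{B(x,1)}|\psi|^{2q}\leq L^{2-\xi(q)+3\delta q}\,.
\end{equation}
This is the first bound in \eqref{eq:upper}. If $q\geq q_c$, we use \eqref{eq:sum} for $q'$ slightly below $q_c$, together with $\sum y_x^q\leq(\sum y_x^{q'})^{q/q'}$ and $\tau(q_c)/q_c=\alpha_0-2\gamma$. The second bound is trivial for $\alpha=\alpha_0$. Otherwise it follows from the first, applied with $q=(\alpha_0-\alpha)/\gamma^2$, for which $\alpha q-\tau(q)=f(\alpha)$.

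\emph{Lower bounds.} One of the two components of $\psi$ has mass at least $L^{-2\delta}/2$ in $\Lambda$. By Remark~\ref{rm:sym}, Lemma~\ref{lm:thick} applies to either component. Taking $t$ small and $a=(\alpha_0-\alpha)/\gamma+5t$ gives the second bound in \eqref{eq:lower}. The first follows from it, since $-\tau(q)$ is the supremum of $f(\alpha)-\alpha q$ over $\alpha\in(\alpha_0-2\gamma,\alpha_0]$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torus}]
Divide the torus into $400$ squares of side $L/20$. On the disc of radius $6L/20$ concentric with any of them, $A$ has the same law as in the plane. The conclusion of Theorem~\ref{th:eig} depends only on $A$ in this disc, so it holds for all the squares. Summing gives the upper bounds. The lower bounds hold because one square carries mass at least $1/400$. As $f$ is continuous, replacing $L/20$ by $L$ does not affect the exponents.

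Next, let $\ell:=L^{1-\delta/(2z)}$. The torus contains $\gtrsim L^{\delta/z}$ disjoint discs of radius $3\ell$. By Proposition~\ref{pr:test}, each of them supports with high probability a function $\phi\neq0$ with $\|D\phi\|_2\leq L^{-z+\delta}\|\phi\|_2$. By Markov's inequality, with high probability at least half of them do. The min-max principle for $H_L^2$ gives the required number of eigenvalues.
\end{proof}

\section{Multifractal analysis of the local density of states}\label{sec:ldos}
In this section $H$ acts on $L^2(\R^2,\C^2)$.

\subsection{Definition of the LDOS}
For $E\in(0,1]$, let $P_E$ be the spectral projection of $H$ onto $[-E,E]$. By Lemma~\ref{lm:ell}, functions in its range are continuous, and
\begin{equation}\label{eq:PE}
\sup_{B_2}|P_E\psi|\prec\|\psi\|_2\,.
\end{equation}

\begin{definition}
Let $(\psi^{(j)})_j$ be an orthonormal basis of the range of $P_E$. The LDOS at the origin, integrated over $[-E,E]$, is
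\begin{equation}\label{eq:nu}
\nu(E):=\sum_j|\psi^{(j)}(0)|^2=\sum_{i=1,2}\sup\big\{|\psi_i(0)|^2:\psi=P_E\psi\,,\ \|\psi\|_2\leq1\big\}\,.
\end{equation}
\end{definition}

\subsection{Study of the moments}
Recall that $\zeta(q)=\xi(q\wedge q_*)$.

\begin{theorem}\label{th:ldos}
Let $\gamma>0$, $q,q'\geq0$ and $\theta\in(0,1]$. Write $E=L^{-z}$, $L'=L^\theta$ and $E'=(L')^{-z}$. Then, as $L\to\infty$,
\begin{equation}\label{eq:joint}
\E\big[\nu(E)^q\,\nu(E')^{q'}\big]=(L/L')^{-\zeta(q)}(L')^{-\zeta(q+q')}L^{o(1)}\,.
\end{equation}
Moreover, $\log\nu(E)/\log L\to-\alpha_0$ in probability, and for $\alpha\in(0,\alpha_0]$,
\begin{equation}\label{eq:tail}
\P\big(\nu(E)\geq L^{-\alpha}\big)=L^{-(\alpha_0-\alpha)^2/(2\gamma^2)+o(1)}\,.
\end{equation}
\end{theorem}

One checks that $\zeta(1)=2$ for every $\gamma$, in agreement with the prediction of \cite{HLD,MDH} for the mean. The choice $q=q'=1$ then gives the generalized Chalker scaling of \cite{CF}, in a form averaged over the disorder and over energy windows.

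\begin{corollary}\label{cor:chalker}
Let $E'=E^\theta$ with $\theta\in(0,1]$. As $E\searrow0$,
\[
\frac{\E[\nu(E)\nu(E')]}{\E[\nu(E)]\,\E[\nu(E')]}=(E')^{-(2-d_2)/z+o(1)}\,,\qquad
d_2:=\zeta(2)-2=\begin{cases}2-\gamma^2\,,&\text{if }\gamma^2\leq4/3\,,\\ (4-\gamma^2)^2/(8\gamma^2)\,,&\text{if }4/3\leq\gamma^2\leq4\,,\\ 0\,,&\text{if }\gamma^2\geq4\,.\end{cases}
\]
\end{corollary}

The lower bounds in the theorem come from the following estimate of the LDOS at a thick point.

\begin{proposition}\label{pr:ldoslower}
Fix $a_1,a_2\geq0$ with $a_1+a_2\leq\alpha_0/\gamma$. Let $G:=a_1W_{\ell_1}+a_2W_{\ell_2}$, where $1\leq\ell_1,\ell_2\leq L^{O(1)}$. Then, for each $\eta>0$,
\[
\P^G\big(\nu(L^{-z})\geq L^{-\alpha_0-\eta}e^{\gamma W_L}\big)\longrightarrow1\,.
\]
\end{proposition}
\begin{proof}
In this proof, $o(1)$ denotes a quantity that tends to zero in $\P^G$-probability. We first claim that
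\begin{equation}\label{eq:underQ}
S+V_L(0)+\mu^-(B_{3L})+\mu^+(B_L)\leq L^{o(1)}\,.
\end{equation}
By \eqref{eq:shift}, the shift of $Y$ on $B_{4L}$ lies between $-O(1)$ and $\frac{\alpha_0}\gamma\log_+\frac L{1+|y|}+O(1)$. It therefore increases the first three terms by at most a constant factor, and Lemmas~\ref{lm:Z} and~\ref{lm:V} bound them. After the shift, the last term is bounded by a constant times
\[
\sum_\ell(L/\ell)^{\alpha_0}\mu^+(B_\ell)=\sum_\ell e^{\gamma(X_\ell(0)-X_L(0))}Z^+(0,\ell)\,,
\]
where $\ell$ runs over the powers of two in $[1,2L]$ and the field has law $\P$. The $O(\log L)$ centred Gaussian variables in this sum have variance $O(\log L)$, so their maximum is $o(\log L)$ in probability. Since $Z^+$ is tame, \eqref{eq:underQ} follows.

Fix $\delta>0$, and let $M:=L^{1+\delta}$ and $E:=L^{-z}$. Let $\Phi:=(\phi_M,0)$, with $\phi_M$ as in Proposition~\ref{pr:test}. Under $\P^G$, the variable $W_M-W_L$ is Gaussian, with mean bounded below and variance $O(\log L)$. Using \eqref{eq:underQ} at scale $M$, we obtain
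\[
\|\Phi\|_2\leq L^{o(1)}\,,\qquad\|H\Phi\|_2\leq L^{-z-z\delta+o(1)}\,,\qquad|\phi_M(0)|^2\geq L^{-\alpha_0-\alpha_0\delta-o(1)}e^{\gamma W_L}\,.
\]
We now show that projecting $\Phi$ hardly changes its value at the origin. Let $\chi:=\Phi-P_E\Phi$. By the spectral theorem, $\|H\chi\|_2\leq\|H\Phi\|_2$ and $\|\chi\|_2\leq L^z\|H\Phi\|_2$. On $B_2$ we have $H\Phi=0$, and hence $H\chi=-P_EH\Phi$. Thus $\sup_{B_2}|H\chi|\prec\|H\Phi\|_2$ by \eqref{eq:PE}. Proposition~\ref{pr:reg}(i) at scale $L$ and \eqref{eq:underQ} then give
\[
|\chi_1(0)|^2\prec L^{2z}\|H\Phi\|_2^2\,\Gamma_L^+\leq L^{-\alpha_0-2z\delta+o(1)}e^{\gamma W_L}\,.
\]
Since $2z>\alpha_0$, we have $|\chi_1(0)|\leq|\phi_M(0)|/2$ with $\P^G$-probability tending to one. On this event, testing \eqref{eq:nu} with $P_E\Phi$ yields
\[
\nu(E)\geq\frac{|\phi_M(0)|^2}{4\|\Phi\|_2^2}\geq L^{-\alpha_0-\alpha_0\delta-o(1)}e^{\gamma W_L}\,.
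\]
It suffices to take $\delta<\eta/\alpha_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:ldos}]
\emph{Upper bounds.} If $\psi=P_E\psi$ and $\|\psi\|_2\leq1$, then $\|H\psi\|_2\leq L^{-z}$, and $\sup_{B_2}|H\psi|\prec L^{-z}$ by \eqref{eq:PE}. Proposition~\ref{pr:reg}(i) and Remark~\ref{rm:sym} give $\nu(E)\prec\Gamma_L$, while \eqref{eq:PE} gives $\nu(E)\prec1$. The same holds at scale $L'$. For $\eta\in(0,1)$, define $r$ and $r'$ by
\[
r:=(1-\eta)(q\wedge q_*)\,,\qquad r+r':=(1-\eta)\big((q+q')\wedge q_*\big)\,.
\]
Then $0\leq r\leq q$ and $0\leq r'\leq q'$, so that $\nu(E)^q\nu(E')^{q'}\prec\Gamma_L^r\Gamma_{L'}^{r'}$. We apply Lemma~\ref{lm:Gamma} and let $\eta\searrow0$ to obtain the upper bound in \eqref{eq:joint}. Markov's inequality with $q=(\alpha_0-\alpha)/\gamma^2$ gives the upper bound in \eqref{eq:tail}. Together with Proposition~\ref{pr:ldoslower} for $G=0$, this proves the convergence in probability.

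\emph{Lower bounds.} Let $G$ be as in Proposition~\ref{pr:ldoslower}. Under $\P^G$ we have $G=\Var(G)+o(\log L)$ in probability. Hence, for any events $F_L$,
\begin{equation}\label{eq:cost}
\P^G(F_L)\to1\quad\Longrightarrow\quad\P(F_L)\geq L^{-o(1)}e^{-\Var(G)/2}\,.
\end{equation}
Take $b:=\gamma(q\wedge q_*)$, $b':=\gamma((q+q')\wedge q_*)$ and $G:=bW_L+(b'-b)W_{L'}$. Then $b'\leq\alpha_0/\gamma$ and
\[
\Var(G)=b^2\log(L/L')+b'^2\log L'+O(1)\,.
\]
Under $\P^G$, up to errors $o(\log L)$, we have $W_{L'}=b'\log L'$ and $W_L-W_{L'}=b\log(L/L')$. We apply Proposition~\ref{pr:ldoslower} at the scales $L$ and $L'$, and then \eqref{eq:cost}. This shows that the left-hand side of \eqref{eq:joint} is at least
\[
L^{-o(1)}\,(L/L')^{-q(\alpha_0-\gamma b)-b^2/2}\,(L')^{-(q+q')(\alpha_0-\gamma b')-b'^2/2}\,.
\]
The two exponents equal $-\zeta(q)$ and $-\zeta(q+q')$. The lower bound in \eqref{eq:tail} follows in the same way from $G=aW_L$, with $a$ decreasing to $(\alpha_0-\alpha)/\gamma$.
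\end{proof}

\appendix
\section{Proofs of Propositions~\ref{pr:reg} and~\ref{pr:test}}\label{app:props}
Both proofs use the following lemma, in which $\cA:=B_{3L}\setminus B_{2L}$. The weighted maximum in its proof is a classical device, close to the argument of Domar \cite{Domar}.

\begin{lemma}\label{lm:bergman}
For every $F$ holomorphic in a neighbourhood of $B_{3L}$, and for either sign,
\[
\sup_{B_{2L}}|F|^2\prec\int_\cA|F|^2\,\d\mu^\pm\,.
\]
\end{lemma}
\begin{proof}
Let $K$ be the best constant in this inequality. Fix an integer $N\geq1$ and $F\not\equiv0$. Let $d(x):=3-|x|/L$, let $x_0$ maximize $d^N|F|$ over $\{5L/2\leq|x|\leq3L\}$, and set $d_0:=d(x_0)\in(0,1/2]$. By the maximum principle, $|F|\leq(2d_0)^N|F(x_0)|$ on $B_{5L/2}$. It follows that $|F|\leq2^N|F(x_0)|$ on $B(x_0,d_0L/2)\subset\cA$. By Cauchy's estimate, $|F|\geq|F(x_0)|/2$ on $B(x_0,c_Nd_0L)$ for some $c_N\in(0,1/2)$. This disc contains a disc $B(x,rL)$, where $r$ is a power of two comparable with $d_0$ and $x\in rL\Z^2$. Therefore
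\[
K\leq C_N\ \sup_{r\in\{1,1/2,1/4,\dots\}}\ \max_{x\in rL\Z^2\cap B_{3L}}\ \frac{r^{2N}}{\mu^\pm(B(x,rL))}\,.
\]
For each $m>0$ there is $c(m)$ such that $\E[\mu^\pm(B(x,rL))^{-m}]\leq L^{o(1)}r^{-c(m)}$. If $rL\geq1$, this follows from \eqref{eq:factor}, Lemma~\ref{lm:Z} and the Cauchy--Schwarz inequality. If $rL<1$, Jensen's inequality gives the bound $L^{O(1)}r^{-2m}$, and $L<1/r$. Hence
\[
\E[K^m]\leq C_N^mL^{o(1)}\sum_rr^{2Nm-2-c(m)}\,.
\]
The series converges for $N$ large. Since $K$ does not depend on $N$, it is subpolynomial.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:reg}]
Note that $m^+m^-=L^{-2z-2}$. By \eqref{eq:D} and \eqref{eq:amp},
\begin{equation}\label{eq:dbar}
2|\bar\partial u|=|D\phi|/\sqrt{m^+}=L^{z+1}\sqrt{m^-}\,|D\phi|\,.
\end{equation}
Write $\|D\phi\|$ for the norm in $L^2(B_{4L})$. For $x\in B_{3L}$, let $J(x):=\int_{B(x,1)}|x-y|^{-1}|D\phi(y)|\,\d y$. Suppose that a function $k$ satisfies
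\begin{equation}\label{eq:kernel}
|k(y)|\lesssim\frac R{|x-y|(R+|x-y|)}\,,\qquad y\in B_{4L}\,.
\end{equation}
We use the Cauchy--Schwarz inequality where $|x-y|>1$, and Lemma~\ref{lm:osc} where $|x-y|\leq1$. With \eqref{eq:dbar}, this gives
\begin{equation}\label{eq:CS}
\Big|\int_{B_{4L}}k\,\bar\partial u\,\d y\Big|^2\prec L^{2z}\|D\phi\|^2\,V_R(x)+\frac{J(x)^2}{m^+(x)}\,.
\end{equation}
Moreover, $V_R(x)\gtrsim L^2\mu^-(B(x,1))$, so that $1/m^+(x)\prec L^{2z}V_R(x)$. Consequently,
\begin{equation}\label{eq:CS2}
\Big|\int_{B_{4L}}k\,\bar\partial u\,\d y\Big|^2\prec L^{2z}\big(\|D\phi\|+\|D\phi\|_{L^\infty(B(x,1))}\big)^2\,V_R(x)\,.
\end{equation}

We decompose the amplitude as
\[
u=F+w\,,\qquad w(x):=\frac1\pi\int_{B_{4L}}\frac{\bar\partial u(y)}{x-y}\,\d y\,,
\]
so that $F$ is holomorphic in the interior of $B_{4L}$. The kernel $k(y)=1/(x-y)$ satisfies \eqref{eq:kernel} with $R=L$. We integrate \eqref{eq:CS} against $\mu^+$, and use that $\|J\|_{L^2(B_{3L})}\lesssim\|D\phi\|$ by Young's inequality. This yields
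\begin{equation}\label{eq:wL2}
\int_{B_{3L}\setminus B_L}|w|^2\,\d\mu^+\prec L^{2z}\|D\phi\|^2\,S\,.
\end{equation}
Since $\int_{B_{4L}}|u|^2\d\mu^+\leq\cN_L(\phi)^2$, Lemma~\ref{lm:bergman} and Cauchy's estimate give
\begin{equation}\label{eq:F}
\sup_{B_L}\big(|F|^2+L^2|F'|^2\big)\prec\cN_L(\phi)^2\,S\,.
\end{equation}

For $x\in B_1$ we have $m^+(x)\prec m^+(0)$ and $V_L(x)\lesssim V_L(0)$. Thus (i) follows from \eqref{eq:CS2} and \eqref{eq:F}. For (ii), let $c$ be the centre of $Q$ and set
\[
u_Q:=F(c)+\frac1\pi\int_{B_{4L}\setminus B(c,2R)}\frac{\bar\partial u(y)}{c-y}\,\d y\,.
\]
For $x\in Q$, the kernel $k(y)=(x-y)^{-1}-(c-y)^{-1}\mathbf 1_{\{|y-c|>2R\}}$ satisfies \eqref{eq:kernel}. Hence \eqref{eq:CS2} bounds the contribution of $w$ to $u(x)-u_Q$, and \eqref{eq:F} bounds $F(x)-F(c)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:test}]
By Lemma~\ref{lm:bergman} and the Riesz representation theorem, there is a function $g$ on $\cA$ such that
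\[
\int_\cA|g|^2\,\d\mu^-\prec1\,,\qquad F(0)=\int_\cA Fg\,\d\mu^-
\]
for all $F$ holomorphic near $B_{3L}$. Let $\phi_L$ be the function with amplitude
\[
u(x):=1-x\int_\cA\frac{g(y)}{x-y}\,\mu^-(\d y)\,.
\]
If $|x|>3L$, the choice $F(y)=1/(x-y)$ shows that $u(x)=0$. Moreover, $\bar\partial u=-\pi x\,g\,m^-\mathbf 1_\cA\in L^2$. Thus $\phi_L\in W^{1,2}(\R^2)$ and $D\phi_L=0$ on $B_{2L}$. Since $u(0)=1$, we have $|\phi_L(0)|^2=m^+(0)=L^{-\alpha_0}e^{\gamma W_L}$. By \eqref{eq:dbar},
\[
\|D\phi_L\|_2^2\lesssim L^2\int_\cA|g|^2m^+m^-\,\d\mu^-\prec L^{-2z}\,.
\]
As $u$ has compact support, it coincides with the function $w$ of the previous proof. Hence \eqref{eq:wL2} gives $\int_{B_{3L}\setminus B_L}|\phi_L|^2\prec S$. On $B_L$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:near1}
|u(x)-1|^2\prec(|x|/L)^2\mu^-(B_{3L})\,,
\end{equation}
and the upper bound on $\|\phi_L\|_2$ follows.

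Finally, fix $s\in(0,1)$. By \eqref{eq:near1}, with high probability $|u|\geq1/2$ on $B_{L^{1-s}}$. By \eqref{eq:factor} and Lemma~\ref{lm:Z}, with high probability this disc has $\mu^+$-mass at least $L^{-(\alpha_0+1)s}$. Since $s$ is arbitrary, the lower bound follows.
\end{proof}

\section{Negative moments at strong disorder}\label{app:neg}
We complete the proof of Lemma~\ref{lm:Z}. By symmetry, it is enough to consider $Z_\ell:=Z^+(0,\ell)$.

\begin{proposition}
If $\gamma\geq2$ and $m>0$, then $\E[Z_\ell^{-m}]\leq\ell^{o(1)}$ as $\ell\to\infty$. This moment is also bounded for $\ell$ in compact subsets of $[1,\infty)$.
\end{proposition}
\begin{proof}
The second claim follows from Jensen's inequality. For the first, consider the convex function
\[
\Psi_\ell(a):=\frac1{\log\ell}\,\E\Big[\log\int_{B_\ell}e^{a(X(y)-X_\ell(0))}\d y\Big]\,.
\]
By Proposition~\ref{pr:gmc}, it converges to $2+a^2/2$ for $a\in[0,2)$. By convexity, $\liminf_\ell\Psi_\ell(\gamma)\geq4+2(\gamma-2)=\alpha_0$. In other words, $\E[\log Z_\ell]\geq-o(\log\ell)$. Lemma~\ref{lm:conc} then gives
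\begin{equation}\label{eq:small}
\E[Z_\ell^{-s}]\leq\ell^{\gamma^2s^2/2+o(1)}\,,\qquad s>0\,.
\end{equation}

Fix an integer $n\geq1$ and let $\ell':=\ell/(4n)$. Choose $n$ discs $B(x_j,\ell')\subset B_\ell$ at mutual distance at least $\ell'$. On their union, consider the field made of independent copies of $X-X_{\ell'}(x_j)$, one for each disc, plus a common independent Gaussian constant. By \eqref{eq:cov}, if the variance of this constant is large enough in terms of $n$, the covariance of this field dominates that of $X-X_\ell(0)$. The variances of the two fields differ by $O_n(1)$. Let $Z^{(1)},\dots,Z^{(n)}$ be independent copies of $Z_{\ell'}$. By Lemma~\ref{lm:kahane}, the inequality of arithmetic and geometric means, and \eqref{eq:small},
\[
\E[Z_\ell^{-m}]\leq C_{n,m}\,\E\Big[\Big(\sum_{j=1}^nZ^{(j)}\Big)^{-m}\Big]\leq C_{n,m}\,\E\big[Z_{\ell'}^{-m/n}\big]^n\leq\ell^{\gamma^2m^2/(2n)+o(1)}\,.
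\]
Since $n$ is arbitrary, the proof is complete.
\end{proof}

\section{Gaussian toolbox}\label{app:gauss}
Below, $\mathsf X$ and $\mathsf Y$ are continuous centred Gaussian fields on a compact set $U\subset\R^2$ of positive area.

\begin{lemma}[Girsanov's theorem, see {\cite[Appendix~C]{Ber}}]\label{lm:girsanov}
Let $G$ be centred and jointly Gaussian with $\mathsf X$. The law of $\mathsf X$ under $\P^G$ is the law of $\mathsf X+\Cov(\mathsf X(\cdot),G)$ under $\P$. The same holds jointly for several fields.
\end{lemma}

\begin{lemma}[Kahane's inequality \cite{Kahane}]\label{lm:kahane}
Suppose that the covariance of $\mathsf X$ is pointwise at most that of $\mathsf Y$. If $\varphi:(0,\infty)\to\R$ is convex and grows at most polynomially at $0$ and $\infty$, then
\[
\E\Big[\varphi\Big(\int_Ue^{\mathsf X-\Var(\mathsf X)/2}\,\d x\Big)\Big]\leq\E\Big[\varphi\Big(\int_Ue^{\mathsf Y-\Var(\mathsf Y)/2}\,\d x\Big)\Big]\,.
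\]
\end{lemma}

\begin{lemma}[Gaussian concentration, see {\cite[Chapter~5]{BLM}}]\label{lm:conc}
Let $F$ be either $\sup_U\mathsf X$ or $\log\int_Ue^{\mathsf X}\d x$, and let $v:=\sup_U\Var(\mathsf X)$. Then $\E[e^{\lambda(F-\E[F])}]\leq e^{\lambda^2v/2}$ for all $\lambda\in\R$.
\end{lemma}

\begin{lemma}[Pitt's inequality \cite{Pitt}]\label{lm:pitt}
Consider a Gaussian vector with non-negative covariances. If $F_1$ is a non-negative increasing function of this vector and $F_2$ is a non-negative decreasing one, then $\E[F_1F_2]\leq\E[F_1]\,\E[F_2]$.
\end{lemma}

\end{document}
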